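\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{teo2}{Theorem}
\newtheorem{exm}[teo2]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The conductance of Galton--Watson trees]
{Absolute continuity of the conductance of \\ Galton--Watson trees through \\ fixed points of generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the effective conductance of a supercritical Galton--Watson tree with random weights. This setting includes biased random walks, random walks in random environment and independent resistances. Lyons, Pemantle and Peres asked whether the conductance of a Galton--Watson tree has an absolutely continuous law. We prove that it does: on a transient weighted tree the conductance is either constant or absolutely continuous, with no moment assumption. For biased walks we determine the regularity of the density. In particular, for the simple random walk the escape probability has an infinitely differentiable density if and only if the offspring distribution has moments of all orders.
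\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We consider a Galton--Watson tree with root $o$ and mean offspring $m>1$ as an electrical network, in which each edge between generations $n-1$ and $n$ has conductance $\lambda^{-n}$ (where $\lambda>0$). Let $C$ be the effective conductance from $o$ to infinity. The random variable $\beta:=C/(1+C)$ has two probabilistic meanings:
\begin{enumerate}[$(i)$]
\item it is the \textit{escape probability} of the $\lambda$-biased random walk, that is, the probability that the walk started at $o$ never visits an additional parent of $o$;
\item it is the \textit{survival probability} of the branching random walk started at $o$, in which a particle dies at rate $1$ and sends offspring at rate $1/\lambda$ to each child of its site.
\end{enumerate}
If $\lambda<m$, then $\beta>0$ almost surely on the event that the tree is infinite (see \cite{cf:L90}). If $Z$ is the number of children of $o$ and $\beta_1,\beta_2,\ldots$ are independent copies of $\beta$, independent of $Z$, then
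\begin{equation}\label{eq:rde}
\beta\overset{d}{=}\frac{\beta_1+\cdots+\beta_Z}{\lambda+\beta_1+\cdots+\beta_Z}.
\end{equation}

The dimension of harmonic measure \cite{cf:LPP95} and the speed of the biased walk \cite{cf:A} are both expressed through the law of $\beta$, but little is known about this law. Lyons, Pemantle and Peres computed it numerically for $\lambda=1$, found what looks like a density, and asked whether it is absolutely continuous (see \cite{cf:LPP97} and \cite[Chapter~17]{cf:LP}). To our knowledge the question has remained open.

The closest results concern two simpler equations. If the branching is removed from~\eqref{eq:rde} and the randomness is put in the coefficients, one obtains a random continued fraction. Lyons \cite{cf:L00} studied such a family and proved that its law is singular for a range of parameters. Simon, Solomyak and Urba\'nski \cite{cf:SSU} proved absolute continuity for almost every parameter in another range. If instead the nonlinearity is removed, one obtains the equation of the limit of a branching martingale. For this equation absolute continuity is classical (see \cite{cf:Du} and \cite{cf:Liu}), and the proofs use a closed equation for the characteristic function, which~\eqref{eq:rde} does not provide.

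We answer the question affirmatively, for every nondeterministic offspring distribution and every $\lambda<m$ (Corollary~\ref{cor:LPP}). More generally we allow arbitrary random weights, and we prove that the conductance of a transient weighted Galton--Watson tree is either constant or absolutely continuous (Theorem~\ref{th:ac}). There are no exceptional parameters and no moment conditions. For the biased walk we then find the number of integrable derivatives of the density, under a moment condition (Theorem~\ref{th:sobolev}), and we characterize the cases where the density is smooth (Corollary~\ref{cor:smooth}).

Equation~\eqref{eq:rde} has a counterpart in the work of Bertacchi and Zucca \cite{cf:BZ}. They treat the sites of a weighted graph as the types of a branching process and identify the survival probabilities with the largest fixed point of the map $H(v)=Kv/(1+Kv)$. Any $v$ with $H(v)\ge v$ then gives a lower bound. The same description holds for each realization of the tree. Our proof first produces a binary subtree on which the fixed point is bounded below. There the strict subhomogeneity of the map, which is also behind \cite[Theorem~4.2(a)]{cf:BZ}, becomes a uniform contraction, and its linear fractional form controls the distortion. Hence each ray of the subtree perturbs $C$ at every small scale. To estimate the characteristic function at frequency $\theta$ we perturb $C$ at scale $1/\theta$ along $(\log\theta)^2$ rays at once. These perturbations are independent, and they are additive up to an error close to $\theta^{-2}$. A last fixed point inequality removes the singular part.

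Some of the other ingredients have precedents. The construction of the binary subtree is that of Pakes and Dekking \cite{cf:PD}. Linearizing a map at a scale adapted to the frequency is a device which goes back to Kaufman \cite{cf:K}. Iterative improvements of Fourier decay were used for a linear equation by Fill and Janson \cite{cf:FJ}.

Section~\ref{sec:def} contains the definitions and the facts on fixed points that we need. In Section~\ref{sec:binary} we construct the binary subtree and study its rays. The main results are in Section~\ref{sec:law}: absolute continuity in Section~\ref{subsec:ac} and regularity in Section~\ref{subsec:reg}. Section~\ref{sec:examples} collects some examples.

\section{Basic definitions and preliminaries}\label{sec:def}

\subsection{Weighted trees}\label{subsec:trees}

Let $T$ be a locally finite ordered tree with root $o$. We write $x\to y$ if $y$ is a child of $x$, and we denote by $T_x$ the subtree formed by $x$ and its descendants. A \textit{weighted tree} carries two numbers $k_y,r_y\in(0,\infty)$ on the edge entering each vertex $y\neq o$. The conductance of this edge is $\pi(y)/r_y$, where $\pi(y)$ is the product of the weights $k$ along the path from $o$ to $y$.

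The \textit{mark} of $x$ consists of the number $Z_x$ of its children and of the pairs $(k_y,r_y)_{x\to y}$. In a \textit{weighted Galton--Watson tree} the marks are independent and identically distributed. The entries of a single mark may depend on each other in any way. We denote by $f$ the generating function of $Z:=Z_o$ and by $q$ the probability that $T$ is finite. We always assume that $m:=\E Z\in(1,\infty]$.

The biased walk corresponds to $k\equiv1/\lambda$ and $r\equiv1$. Random walks in random environment correspond to $r\equiv1$, and independent resistances to $k\equiv1$.

\subsection{Generating functions and fixed points}\label{subsec:fixed}

We use the following form of \cite[Proposition~2.1 and Corollary~2.2]{cf:BZ}.

\begin{pro}\label{pro:fixed}
Let $Q$ be a countable product of closed subintervals of $[0,\infty]$, with the pointwise order and topology, and let $W:Q\to Q$ be continuous and nondecreasing. The iterates under $W$ of the largest element of $Q$ decrease to the largest fixed point $z$ of $W$. Moreover $z\ge y$ whenever $W(y)\ge y$.
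\end{pro}

\begin{proof}
By induction the iterates decrease and stay above every such $y$. By continuity their limit is a fixed point.
\end{proof}

Given a weighted tree, define a map $G$ on $[0,\infty]^T$ by
\begin{equation}\label{eq:G}
G(u)(x):=\sum_{y:\,x\to y}\frac{k_y\,u(y)}{1+r_y\,u(y)},
\end{equation}
where a term equals $k_y/r_y$ if $u(y)=\infty$. Let $w$ be the largest fixed point of $G$. It is finite, and $w(x)$ depends only on the marks in $T_x$. By the series and parallel laws, $G^n(\infty)(o)$ is the effective conductance between $o$ and generation $n$. Thus $C:=w(o)$ is the effective conductance from $o$ to infinity.

Suppose that $r\equiv1$ and put $Kv(x):=\sum_{y:\,x\to y}k_yv(y)$. Then $v:=w/(1+w)$ is the largest fixed point in $[0,1]^T$ of
\[
H(v)=\frac{Kv}{1+Kv}.
\]
This is the map associated in \cite[Section~3.1]{cf:BZ} to the branching random walk with rates $K$. For $k\equiv1/\lambda$ we have $v(o)=\beta$.

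\subsection{Removing the finite branches}\label{subsec:reduction}

Let $T^*$ be the weighted tree formed by the vertices $x$ such that $T_x$ is infinite. The next statement is the usual Harris decomposition.

\begin{pro}\label{pro:reduction}
Suppose that $\Prob(C>0)>0$. Conditionally on $T$ being infinite, $C>0$ almost surely and $T^*$ is a weighted Galton--Watson tree with conductance $C$. Its offspring number $Z^*$ has generating function
\[
f^*(s)=\frac{f(q+(1-q)s)-q}{1-q}.
\]
In particular $Z^*\ge1$, $\Prob(Z^*=1)=f'(q)<1$ and $\Prob(Z^*\ge\ell)\le\Prob(Z\ge\ell)/(1-q)$.
\end{pro}

\begin{proof}
By~\eqref{eq:G}, $C=0$ if and only if $w$ vanishes at all children of $o$. Hence $\Prob(C=0)$ is a fixed point of $f$ smaller than $1$, so it equals $q$. Finite trees have $C=0$, whence the first claim.

Every fixed point of $G$ vanishes outside $T^*$. Therefore restriction to $T^*$ is an order preserving bijection between the fixed points for $T$ and those for $T^*$, and the two conductances agree.

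Given the mark of $o$, the subtrees of its children are independent and each is infinite with probability $1-q$. Given also which of them are infinite, these are independent copies of $T$ conditioned to be infinite. Iterating, we see that the marks of $T^*$ are i.i.d., with the stated offspring law.
\end{proof}

From now on we assume that $\Prob(C>0)>0$, and $\mu$ denotes the law of $C$ given that $T$ is infinite.

\section{Binary subtrees}\label{sec:binary}

In this section we suppose that $Z\ge1$ almost surely and that $\mu$ is not a point mass. All constants depend only on the law of the marks.

The size of generation $n$ tends to infinity almost surely. Fix $n$ such that it is at least $5$ with probability larger than $3/4$. If a vertex $x$ has at least five descendants $n$ generations below it, we call the first five $x^*,x^1,x^2,x^3,x^4$. Let $B\ge2$ and $I:=[1/B,B]$. We say that $x$ is \textit{regular} if
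\begin{enumerate}[$(i)$]
\item the vertices $x^*,x^1,\ldots,x^4$ exist;
\item each vertex of $T_x$ at distance less than $n$ from $x$ has at most $B$ children, and all the weights in its mark belong to $I$;
\item $\xi_x:=w(x^*)\in I$.
\end{enumerate}
Fix $B$ so large that $\Prob(o\text{ is regular})\ge3/4$ and that $\mu_I:=\mu(\,\cdot\,|I)$ is not a point mass.

Every vertex is called $0$-good. A vertex $x$ is $(j+1)$-good if it is regular and at least two of $x^1,\ldots,x^4$ are $j$-good. These conditions become stronger as $j$ increases, and $x$ is \textit{good} if it satisfies all of them. Let $\mathcal A$ be the event that $o$ is good.

\begin{pro}\label{pro:good}
$\Prob(\mathcal A)\ge1/2$.
\end{pro}

\begin{proof}
Given that $o$ is regular, the weighted subtrees at $o^1,\ldots,o^4$ are independent copies of $T$. Hence $\tau_j:=\Prob(o\text{ is $j$-good})$ satisfies $\tau_0=1$ and $\tau_{j+1}=W(\tau_j)$, where
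\[
W(\tau):=\Prob(o\text{ is regular})\,\Prob(\mathrm{Bin}(4,\tau)\ge2).
\]
Since $W(1/2)\ge\frac34\cdot\frac{11}{16}>\frac12$, the claim follows from Proposition~\ref{pro:fixed}.
\end{proof}

If $x$ is good, then at least two of $x^1,\ldots,x^4$ are good. We call the first two $x'$ and $x''$. On $\mathcal A$, the vertices obtained from $o$ by iterating $x\mapsto x'$ and $x\mapsto x''$ form a full binary tree $\B$.

\begin{pro}\label{pro:structure}
There are an interval $J=[a,b]\subset(0,\infty)$, a constant $L\ge2$ and a $\sigma$-field $\mathcal G$, which determines $\mathcal A$ and $\B$, such that the following hold on $\mathcal A$, conditionally on $\mathcal G$.
\begin{enumerate}[(a)]
\item The weighted subtrees $T_{x^*}$, $x\in\B$, are independent, and each $\xi_x$ has law $\mu_I$. For $x\in\B$, the value $w(x)$ is a function of the subtrees $T_{z^*}$ with $z\in\B\cap T_x$.
\item For $x\in\B$ we have $w(x)\in J$ and
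\[
w(x)=\Psi_x(w(x'),w(x''),\xi_x),
\]
where $\Psi_x:J\times J\times I\to J$ is smooth and determined by $\mathcal G$. Its first order partial derivatives belong to $[1/L,L]$, and those of second order are bounded in modulus by $L$.
\item As a function $g$ of its first argument, $\Psi_x$ is linear fractional with nonnegative coefficients, and $yg'(y)\le(1-1/L)g(y)$ for all $y\in J$.
\end{enumerate}
\end{pro}

\begin{proof}
(a) Explore the tree from $o$ by iterating the maps $x\mapsto x^i$, $1\le i\le4$, whenever they are defined. Let $S$ be the set of the vertices $x$ reached in this way for which $x^*$ exists. The subtrees $T_{x^*}$, $x\in S$, are disjoint, and the exploration uses only the marks of vertices outside them, which we call outer marks. Given the outer marks, these subtrees are therefore independent copies of $T$.

The event $\mathcal A$ and the set $\B\subset S$ depend only on the outer marks and on the indicators of the events $\{\xi_x\in I\}$, $x\in S$. Let $\mathcal G$ be generated by these data and by the weighted subtrees $T_{x^*}$ with $x\in S\setminus\B$ (where $\B:=\emptyset$ outside $\mathcal A$). The only information in $\mathcal G$ about $T_{x^*}$, for $x\in\B$, is that $\xi_x\in I$. All the other marks are determined by $\mathcal G$. This proves (a).

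(b) Apply~\eqref{eq:G} $n$ times to express $w(x)$ through the values of $w$ at the vertices $n$ generations below $x$. Apart from those at $x'$, $x''$ and $x^*$, these values are determined by $\mathcal G$. This defines $\Psi_x$.

Each step of the computation is a sum of at most $B$ terms $ku/(1+ru)$ with $k,r\in I$. Hence all the values computed are at most $b:=B^3$, whatever the arguments. For $u\in[0,b]$ we have
\[
\frac{ku}{1+ru}\ge\frac{u}{2B^5},\qquad
\frac1{4B^9}\le\frac{k}{(1+ru)^2}\le B,\qquad
\frac{2kr}{(1+ru)^3}\le2B^2.
\]
Following the path from $x^*$ to $x$, the first inequality gives $\Psi_x\ge a:=B^{-1}(2B^5)^{-n}$. The other two inequalities and the chain rule give the bounds on the derivatives, for $L$ large.

(c) The function $g$ is a composition of $n$ maps of the form
\[
\gamma(u)=c+\frac{ku}{1+ru},\qquad c\ge0.
\]
These are linear fractional with nonnegative coefficients, and so is their composition. Moreover $u\gamma'(u)/\gamma(u)\le1/(1+ru)$, and this logarithmic derivative is multiplicative under composition. The innermost factor is at most $1/(1+a/B)$ and the others are at most $1$. It suffices to increase $L$.
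\end{proof}

\subsection{The rays of the binary subtree}\label{subsec:rays}

We now describe $w$ along a ray $x,x',(x')',\ldots$ of $\B$ when everything off the ray is fixed. For $t\ge0$ let $g_t:J\times I\to J$ be a deterministic map, obtained by fixing the second argument of a function $\Psi$ as in Proposition~\ref{pro:structure}. Let $\xi_t$ have law $\mu_I$ and let $Y_t$ take values in $J$. We suppose that, for every $t$,
\begin{equation}\label{eq:ray}
Y_t=g_t(Y_{t+1},\xi_t),\qquad \xi_0,\ldots,\xi_t,Y_{t+1}\text{ are independent}.
\end{equation}
Put $\Gamma_t:=g_0(\cdot,\xi_0)\circ\cdots\circ g_{t-1}(\cdot,\xi_{t-1})$, so that $Y_0=\Gamma_t(Y_t)$. Put also $d_t:=\max_J\Gamma_t'$ and $\varrho:=(a/b)^2$. Note that $d_0=1$ and that $d_t$ is a function of $\xi_0,\ldots,\xi_{t-1}$.

\begin{pro}\label{pro:ray}
\begin{enumerate}[(a)]
\item For all $t$ we have $\Gamma_t'\ge\varrho d_t$ on $J$, $d_{t+1}\ge\varrho d_t/L$ and $d_t\le(b/a)(1-1/L)^t$.
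\item There is a constant $c_0>0$ such that, for all $t\ge0$ and $\eta>0$,
\[
\big|\E[e^{i\eta Y_0}\,|\,\xi_0,\ldots,\xi_{t-1}]\big|\le1-c_0
\qquad\text{on the event }\{\eta d_t\ge1\}.
\]
\end{enumerate}
\end{pro}

\begin{proof}
(a) By Proposition~\ref{pro:structure}(c), $\Gamma_t'(y)$ is proportional to $(c_1y+c_2)^{-2}$ with $c_1,c_2\ge0$. This gives the first inequality, and the second follows by the chain rule. The third holds because $y\Gamma_t'(y)\le(1-1/L)^t\,\Gamma_t(y)$.

(b) Let $\eps:=1/(LB)$ and let $\sigma$ be the first $s>t$ such that $\eta d_s\le\eps$. By (a), $\sigma$ is a bounded stopping time and $\varrho\eps/L\le\eta d_\sigma\le\eps$. On $\{\sigma=s\}$, condition on $\xi_0,\ldots,\xi_{s-1}$ and $Y_{s+1}$. Then $\xi_s$ still has law $\mu_I$, and
\[
\eta Y_0=\Theta(\xi_s),\qquad \Theta(z):=\eta\,\Gamma_s(g_s(Y_{s+1},z)),\qquad
\frac{\varrho^2\eps}{L^2}\le\Theta'\le\frac1B.
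\]
In particular $\Theta$ varies by at most $1$ on $I$. Let $\xi,\tilde\xi$ be independent with law $\mu_I$. Since $\cos y\le1-y^2/3$ for $|y|\le1$,
\[
\big|\E e^{i\Theta(\xi)}\big|^2=\E\cos\big(\Theta(\xi)-\Theta(\tilde\xi)\big)
\le1-\frac23\Big(\frac{\varrho^2\eps}{L^2}\Big)^2\,\mathrm{Var}(\xi).
\]
The right-hand side is a constant smaller than $1$. Averaging over the conditioning gives the claim.
\end{proof}

\section{The law of the conductance and its regularity}\label{sec:law}

\subsection{Absolute continuity}\label{subsec:ac}

A single ray only keeps the characteristic function away from $1$ in modulus. The next result shows that the effects of many rays multiply.

\begin{pro}\label{pro:fourier}
Under the assumptions of Section~\ref{sec:binary} there is a constant $c$ such that, for all sufficiently large $\theta$,
\[
\big|\E[e^{i\theta C};\mathcal A]\big|\le\frac{(\log\theta)^{c}}{\theta}.
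\]
\end{pro}

\begin{proof}
Choose the integer $h$ so that $M:=2^h$ satisfies $(\log\theta)^2\le M<2(\log\theta)^2$. Note that $L^h=M^{\log_2L}$ is bounded by a fixed power of $\log\theta$.

We work on $\mathcal A$. Let $u_1,\ldots,u_M$ be the vertices at height $h$ in $\B$, and consider the $M$ disjoint rays defined by $u_{j,0}:=u_j$ and $u_{j,t+1}:=(u_{j,t})'$. Condition on $\mathcal G$ and on the subtrees $T_{x^*}$ for all $x\in\B$ which are not on these rays. We prove the bound for this conditional law, with constants which do not depend on the conditioning.

By Proposition~\ref{pro:structure}(a), the values $w((u_{j,t})'')$ are now fixed. The rays are independent, and on each of them the variables $w(u_{j,t})$ and $\xi_{u_{j,t}}$ satisfy~\eqref{eq:ray}. We write $\Gamma_{j,t}$ and $d_{j,t}$ for the corresponding quantities, and we put $X_j:=w(u_j)$. Composing the maps $\Psi_x$ of the first $h$ levels we obtain
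\[
C=F(X_1,\ldots,X_M),
\]
where $F:J^M\to J$ is deterministic and
\begin{equation}\label{eq:F}
L^{-h}\le\partial_jF\le L^h,\qquad|\partial_i\partial_jF|\le L^{3h}.
\end{equation}
The first bound is the chain rule. For the second, let $D_h$ be the best bound for the second derivatives of such a composition with $h$ levels. Then $D_0=0$ and $D_h\le L\cdot L^{2(h-1)}+LD_{h-1}$, so $D_h\le hL^{2h}\le L^{3h}$.

Put $\delta:=L^{h+1}/(\varrho\theta)$, which is smaller than $1$ for large $\theta$. Let $\sigma_j$ be the first $t$ such that $d_{j,t}\le\delta$. By Proposition~\ref{pro:ray}(a),
\begin{equation}\label{eq:window}
L^h/\theta\le d_{j,\sigma_j}\le\delta.
\end{equation}
Let $\mathcal F$ be the $\sigma$-field generated by the variables $\xi_{u_{j,t}}$ with $t<\sigma_j$ and $j\le M$. Each $\sigma_j$ is a stopping time for its own ray, so $X_1,\ldots,X_M$ are independent given $\mathcal F$. The points $y_j:=\Gamma_{j,\sigma_j}(a)$ are $\mathcal F$-measurable and $|X_j-y_j|\le b\delta$. Put $y:=(y_1,\ldots,y_M)$ and $\eta_j:=\theta\,\partial_jF(y)$. By Taylor's formula and~\eqref{eq:F},
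\[
\Big|\theta C-\theta F(y)-\sum_{j=1}^M\eta_j(X_j-y_j)\Big|\le\theta M^2L^{3h}b^2\delta^2.
\]
By~\eqref{eq:F} and~\eqref{eq:window} we have $\eta_jd_{j,\sigma_j}\ge1$. Given $\mathcal F$, the number $\eta_j$ is fixed, so Proposition~\ref{pro:ray}(b) applies to each ray. Therefore
\[
\begin{split}
\big|\E[e^{i\theta C}\,|\,\mathcal F]\big|
&\le\prod_{j=1}^M\big|\E[e^{i\eta_jX_j}\,|\,\mathcal F]\big|+\theta M^2L^{3h}b^2\delta^2\\
&\le(1-c_0)^{(\log\theta)^2}+\frac{b^2M^2L^{5h+2}}{\varrho^2\,\theta}.
\end{split}
\]
The first term decays faster than every power of $\theta$, and the numerator of the second is bounded by a power of $\log\theta$.
\end{proof}

\begin{teo}\label{th:ac}
Consider a weighted Galton--Watson tree with $m\in(1,\infty]$ and $\Prob(C>0)>0$. The law $\mu$ of $C$, given that the tree is infinite, is either a point mass or absolutely continuous.
\end{teo}

\begin{proof}
By Proposition~\ref{pro:reduction} we may suppose that $Z\ge1$ almost surely. Then $f(s)<s$ for all $s\in(0,1)$. Assume that $\mu$ is not a point mass. Let $E$ be a Lebesgue null set such that $\mu$ is absolutely continuous on the complement of $E$, and put $s:=\mu(E)$.

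By Proposition~\ref{pro:fourier} the Fourier transform of the measure $\Prob(C\in\cdot\,,\mathcal A)$ is square integrable, so this measure has a density. Hence $s\le1-\Prob(\mathcal A)\le1/2$ by Proposition~\ref{pro:good}.

Now condition on the mark of $o$ and on the set of the children $y$ such that $w(y)\notin E$. The terms of the sum
\[
C=\sum_{y:\,o\to y}\frac{k_yw(y)}{1+r_yw(y)}
\]
remain independent, and each term with $w(y)\notin E$ has an absolutely continuous law. If there is at least one such term, then $C\notin E$ almost surely. It follows that $s\le\E[s^Z]=f(s)$. Since $s\le1/2$, this forces $s=0$.
\end{proof}

The case $\lambda=1$ of the following corollary answers the question of Lyons, Pemantle and Peres.

\begin{cor}\label{cor:LPP}
Suppose that $k\equiv1/\lambda$ and $r\equiv1$, that $0<\lambda<m$, and that $Z$ is not almost surely constant. Given that the tree is infinite, $C$ and $\beta$ have absolutely continuous laws.
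\end{cor}

\begin{proof}
By \cite{cf:L90}, when $\lambda<m$ the biased walk is transient, that is $C>0$, almost surely on the event that the tree is infinite. If $\mu$ were the point mass at $c>0$, then~\eqref{eq:G} would give $Z^*=\lambda(1+c)$ almost surely. But $Z^*$ is not constant: it has the law of $Z$ if $q=0$, while $\Prob(Z^*=1)=f'(q)\in(0,1)$ if $q>0$. Theorem~\ref{th:ac} concludes the proof.
\end{proof}

\subsection{The regularity of the density}\label{subsec:reg}

We keep the assumptions of Corollary~\ref{cor:LPP}. Let $\nu$ be the law of $\beta$ given that the tree is infinite. We identify absolutely continuous measures with their densities on the whole of $\R$. Put
\[
p:=f'(q),\qquad\kappa:=\max(\lambda,1/\lambda).
\]
The Sobolev space $W^{N,1}(\R)$ has norm $\|g\|_N:=\sum_{i=0}^N\|g^{(i)}\|_{L^1}$, and its elements are of class $C^{N-1}$.

\begin{teo}\label{th:sobolev}
Let $N\ge1$ be an integer.
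\begin{enumerate}[(a)]
\item If $p\kappa^N<1$ and $\E Z^{2N}<\infty$, then $\nu\in W^{N,1}(\R)$.
\item If $\nu\in W^{N,1}(\R)$, then $p\kappa^N<1$. If $\nu$ has a bounded density, then $p\kappa\le1$.
\end{enumerate}
\end{teo}

\begin{proof}
We work on $T^*$ and put $p_\ell^*:=\Prob(Z^*=\ell)$, so that $p_1^*=p$. Let $\varphi(x):=x/(\lambda+x)$. Its $j$-th iterate is
\[
\varphi^j(x)=\frac{x}{\lambda^j+s_jx},\qquad s_j:=1+\lambda+\cdots+\lambda^{j-1}.
\]
Decomposing $T^*$ at its first branching we obtain
\begin{equation}\label{eq:first}
\nu=\sum_{j\ge1}\sum_{\ell\ge2}p^{j-1}p_\ell^*\;\varphi^j_\#(\nu^{*\ell}),
\end{equation}
where $\#$ denotes the image measure. The coefficients add up to $1$.

(a) We first bound the action of $\varphi^j_\#$. Let $P(x):=1/(\varphi^j)'(x)=(\lambda^j+s_jx)^2/\lambda^j$. Put $A_j:=\kappa^j$ if $\lambda\neq1$ and $A_j:=j^2$ if $\lambda=1$. On $[0,\ell]$, the polynomial $P$ and its derivatives are bounded by a constant times $\ell^2A_j$. If $g\in W^{N,1}(\R)$ vanishes outside $[0,\ell]$, then $(\varphi^j_\#g)'=\varphi^j_\#((Pg)')$, and $\varphi^j_\#$ preserves the $L^1$ norm. Hence
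\begin{equation}\label{eq:push}
\|\varphi^j_\#g\|_N\le c\,(\ell^2A_j)^N\|g\|_N,
\end{equation}
with $c$ depending only on $\lambda$ and $N$. Our hypotheses and Proposition~\ref{pro:reduction} give
\[
\Lambda:=c\sum_{j\ge1}\sum_{\ell\ge2}p^{j-1}p^*_\ell\,(\ell^2A_j)^N<\infty.
\]

By Corollary~\ref{cor:LPP}, $\nu$ has a density. Truncating it, we see that $\nu*\nu$ dominates the convolution of two nonzero nonnegative functions in $L^2$, which is continuous. So $\nu*\nu$ dominates a nonzero nonnegative smooth function, and the same is true of $\nu^{*\ell}$ for all $\ell\ge2$. By~\eqref{eq:first} we can write $\nu=g_0+e_0$, where $g_0,e_0\ge0$, $g_0\in W^{N,1}(\R)$ and $e_0$ has mass $\eps_0<1$.

Suppose that $\nu=g_t+e_t$, where $g_t,e_t\ge0$ and $e_t$ has mass $\eps_t\le\eps_0$. Then
\[
\nu^{*\ell}=e_t^{*\ell}+g_t*\sum_{i=0}^{\ell-1}\nu^{*i}*e_t^{*(\ell-1-i)},
\]
and the last sum has mass at most $1/(1-\eps_0)$. Insert this identity in~\eqref{eq:first}. Call $e_{t+1}$ the contribution of the terms $e_t^{*\ell}$, and $g_{t+1}$ the rest. By~\eqref{eq:push},
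\[
\eps_{t+1}\le\eps_t^2,\qquad\|g_{t+1}\|_N\le\frac{\Lambda}{1-\eps_0}\,\|g_t\|_N.
\]
Consequently, for all $t\ge0$ and $\theta>0$,
\[
|\widehat\nu(\theta)|\le\eps_0^{2^t}+\Big(\frac{\Lambda}{1-\eps_0}\Big)^t\,\frac{\|g_0\|_N}{\theta^N}.
\]
Choosing $2^t$ of order $(\log\theta)^2$ we get $|\widehat\nu(\theta)|=O(|\theta|^{-N+1/8})$ as $|\theta|\to\infty$. Thus $|\theta|^N|\widehat\nu(\theta)|^2$ is square integrable, and $\nu*\nu$ has $N$ derivatives in $L^2$. Having compact support, it belongs to $W^{N,1}(\R)$. Finally $\|\nu^{*\ell}\|_N\le\|\nu*\nu\|_N$ for $\ell\ge2$, so~\eqref{eq:first} and~\eqref{eq:push} yield $\|\nu\|_N\le\Lambda\|\nu*\nu\|_N<\infty$.

(b) Since $p<1$, we may suppose that $\lambda\ne1$ and $p>0$. Let $x_0:=\max(0,1-\lambda)$, which is a fixed point of $\varphi$. Since $T^*$ has no leaves, the constant function $v\equiv x_0$ satisfies $H(v)\ge v$. By Proposition~\ref{pro:fixed}, $\nu$ is carried by $[x_0,1]$.

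With probability $p^j$ the first $j$ generations of $T^*$ form a single path. In this case $\beta\le\varphi^j(1)=1/s_{j+1}\le x_0+\kappa^{-j}$. Therefore
\begin{equation}\label{eq:edge}
\nu([x_0,x_0+\kappa^{-j}])\ge p^j\qquad\text{for all }j\ge1.
\end{equation}
If the density is bounded, this gives $p\kappa\le1$. If the density $g$ belongs to $W^{N,1}(\R)$, then Taylor's formula at $x_0$, to the left of which $g$ vanishes, gives
\[
\nu([x_0,x_0+\eps])\le\eps^N\int_{x_0}^{x_0+\eps}|g^{(N)}|=o(\eps^N).
\]
By~\eqref{eq:edge}, $(p\kappa^N)^j\to0$, that is, $p\kappa^N<1$.
\end{proof}

We do not claim that the moment condition in (a) is optimal for a given $N$. For infinite differentiability, however, we obtain an exact criterion.

\begin{cor}\label{cor:smooth}
The density of $\nu$ belongs to $C^\infty(\R)$ if and only if $Z$ has moments of all orders and either $\lambda=1$ or $Z\ge2$ almost surely.
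\end{cor}

\begin{proof}
We have $p\kappa^N<1$ for all $N$ if and only if $\lambda=1$ or $p=0$, and $p=0$ means that $Z\ge2$ almost surely. By Theorem~\ref{th:sobolev}, it only remains to show that smoothness implies the finiteness of all moments.

Let $\bar\beta:=\E\beta>0$. Given $Z=\ell$, the sum $\beta_1+\cdots+\beta_\ell$ lies in $[0,\ell]$ and has mean $\bar\beta\ell$. So it is at least $\bar\beta\ell/2$ with probability at least $\bar\beta/2$. By~\eqref{eq:rde},
\[
\frac{\bar\beta}2\,\Prob(Z\ge\ell)\le\Prob\Big(\beta\ge1-\frac{2\lambda}{\bar\beta\ell}\Big).
\]
A smooth density carried by $[0,1]$ vanishes to infinite order at $1$. Hence the right-hand side decays faster than every power of $\ell$.
\end{proof}

\section{Examples}\label{sec:examples}

Our first example shows that the assumption $m>1$ is needed in Theorem~\ref{th:ac}, and that any amount of branching destroys singularity.

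\begin{exm}\label{exm:1}
Let $r\equiv1$, and let the weights $k$ be independent and uniform on $\{4,8\}$. Let $Z=2$ with probability $\eps$ and $Z=1$ otherwise. The constant function $3$ satisfies $G(3)\ge3$, so $C\ge3$.

If $\eps=0$, then $C$ is a random continued fraction with values in $[3,7]$. The maps $y\mapsto4y/(1+y)$ and $y\mapsto8y/(1+y)$ send this interval onto $[3,7/2]$ and $[6,7]$, with derivatives at most $1/4$ and $1/2$. Thus the law of $C$ has no atoms, and for each $n$ it is carried by a set of length at most $4(3/4)^n$. It is singular continuous.

If $\eps>0$, then $C$ is not constant, because the sum of the weights $k$ in a mark is not. By Theorem~\ref{th:ac} its law is absolutely continuous.
\end{exm}

In the next example the regularity of the density is very sensitive to the bias.

\begin{exm}\label{exm:2}
Let $Z$ be uniform on $\{1,2\}$, so that $m=3/2$ and $p=1/2$. The escape probability has a density for every $\lambda\in(0,3/2)$. By Theorem~\ref{th:sobolev} the density is unbounded if $\lambda<1/2$ and continuous if $\lambda>1/2$. It belongs to $W^{N,1}(\R)$ if and only if $|\log_2\lambda|<1/N$, and it belongs to $C^\infty(\R)$ only for $\lambda=1$.
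\end{exm}

We conclude with two random resistor networks on regular trees.

\begin{exm}\label{exm:3}
Consider Bernoulli percolation with parameter $u\in(1/d,1)$ on the $d$-ary tree, with unit resistances on the open edges. The cluster of the root is a Galton--Watson tree with binomial offspring. By Corollary~\ref{cor:smooth}, given that it is infinite, its conductance has a smooth density.

Consider instead the binary tree with $k\equiv1$ and independent resistances, uniform on $\{1,2\}$. The constant function $1/2$ satisfies $G(1/2)\ge1/2$, so $C>0$. The conductance is not constant, since $2c/(1+c)$ and $2c/(1+2c)$ cannot both be equal to $c>0$. Hence it has a density, although the tree is deterministic and the resistances take only two values.
\end{exm}

\end{document}
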